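\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A short proof of the invariance principle for Mott hopping]
{A short proof of the invariance principle for Mott variable range hopping and other walks on point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caputo, Faggionato and Prescott proved that Mott variable range hopping, and related walks on marked point processes in dimension $d\geq2$, converge to a nondegenerate Brownian motion in almost every environment. We give a short proof of their theorem, under weaker assumptions. Heat kernel bounds, isoperimetry and spatial sublinearity of the corrector are not used. They are replaced by a quenched maximal inequality for antisymmetric additive functionals, which follows from reversibility and ergodicity alone. The geometry of the point process is needed only to show that the diffusion matrix is positive definite.
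\end{abstract}

\maketitle

\section{Introduction and results}

Mott variable range hopping describes an electron moving between the impurities of a disordered solid. It is a reversible random walk on a marked point process, with jumps of unbounded length and with rates that are not uniformly elliptic. The annealed invariance principle for this walk is due to \cite{FSS}. The quenched one was proved in \cite{CF} for $d=1$, and by Caputo, Faggionato and Prescott \cite{CFP} for $d\geq2$. The purpose of this paper is to give a simpler proof of the last result.

\subsection{The model}
Let $\xi$ be a stationary simple point process on $\bbR^d$, viewed as a locally finite set, and let $\xi(B)$ be the number of its points in $B$. Given $\xi$, the points carry independent marks $E_x$ with a common law $\nu$ on $[-1,1]$. The environment is $\om=(\xi,\{E_x\}_{x\in\xi})$, and its law is $\bbP$. For $x,y\in\xi$, not necessarily distinct, set
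\[
c(x,y)=r(y-x)\,e^{-u(E_x,E_y)},\qquad w(x)=\sum_{y\in\xi}c(x,y),\qquad p(x,y)=\frac{c(x,y)}{w(x)} .
\]
Here $u$ and $r$ are measurable, $u$ is symmetric, $r$ is even, and for some $c_0,\alpha>0$
\begin{equation}\label{rates}
0\leq u\leq c_0,\qquad c_0^{-1}\exp(-c_0|x|^\alpha)\leq r(x)\leq c_0\exp(-c_0^{-1}|x|^\alpha).
\end{equation}
The discrete-time random walk (DTRW) has transition probabilities $p(x,y)$, and is extended to real times by $X_t=X_{\lfloor t\rfloor}$. The continuous-time random walk (CTRW) has jump rates $c(x,y)$. Mott's model corresponds to $r(x)=e^{-|x|}$ and $u(E,E')=\beta(|E|+|E'|+|E-E'|)$.

\subsection{Invariance principle}
Write $P_{x,\om}$ for the law of either walk started at $x\in\xi$. Let $\rho=\bbE\,\xi([0,1)^d)$ and $\rho_2=\bbE[\xi([0,1)^d)^2]$, and let $\bbP_0$ be the Palm distribution of $\bbP$, recalled in Section \ref{palm}. Apart from ergodicity and $\rho_2<\infty$, we assume only that vacant regions are unlikely:
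\begin{enumerate}
\item[(V)] There is $K>0$ such that the boxes $B_z=Kz+[0,K)^d$ satisfy
\[
\bbP\bigl(\xi(B_z)=0\text{ for all }z\in\Lambda\bigr)\leq 2^{-10|\Lambda|}\qquad\text{for every finite }\Lambda\subset\bbZ^d .
\]
\end{enumerate}

\begin{theorem}\label{main}
Let $d\geq2$, and let $\alpha>0$ and $\nu$ be arbitrary. Suppose that $\xi$ is stationary and ergodic, has $\rho_2<\infty$, and satisfies {\rm(V)}. Then, for $\bbP_0$--a.e.\ $\om$, both walks are well defined, and the law of $(\eps X_{t/\eps^2})_{t\geq0}$ under $P_{0,\om}$ converges weakly in the Skorohod space $D([0,\infty),\bbR^d)$, as $\eps\to0$, to that of a Brownian motion. The two diffusion matrices are deterministic and positive definite, and
\begin{equation}\label{relation}
D_{CTRW}=\bbE_0w(0)\,D_{DTRW}.
\end{equation}
\end{theorem}

\begin{corollary}\label{strong}
Under the same assumptions, for $\bbP$--a.e.\ $\om$ the same convergence holds under $P_{x,\om}$ for every $x\in\xi$.
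\end{corollary}

The assumptions hold for the homogeneous Poisson process, for diluted lattices, and for every point process admitted in \cite{CFP}; see Section \ref{examples}. Thus these statements contain Theorem 1.2 and Corollary 1.3 of \cite{CFP}.

\subsection{Background and discussion}
As usual, the walk is written as a martingale minus a corrector, and one has to show that the corrector is negligible in almost every environment. Building on \cite{SS,BB,M,BP}, the authors of \cite{CFP} prove that it is uniformly sublinear in space. For this they construct a cluster of good boxes, analyze the excursions into its holes, obtain heat kernel and distance bounds for the walk restricted to the cluster, and establish sublinearity in several stages.

Later methods for ergodic conductances on $\bbZ^d$ use Moser iteration \cite{ADS,BS}, or exit time estimates together with sublinearity on average \cite{BCKW}. They rest on Sobolev inequalities and require moment conditions on the inverse conductances. For walks on point processes, Faggionato \cite{F} proves almost sure homogenization of the semigroup under second moment conditions, but in a sense that averages over the starting point.

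We estimate the corrector only along the path of the walk, a strategy advocated in \cite[Section 2.4]{BCKW}. The key is Theorem \ref{maximal}: if a square integrable function $F$ of a jump changes sign when the jump is reversed, then its sum over the first $n$ jumps is at most of order $\|F\|\sqrt n$, in almost every environment. Since the corrector is an $L^2$ limit of gradients of bounded functions, its negligibility follows at once.

The proof of this inequality starts from the resolvent method of Kipnis and Varadhan \cite{KV}, adapted to antisymmetric functionals in \cite{DFGW}. Let $g_\la$ solve the resolvent equation for the drift of $F$. The gradients of $g_\la$ converge in $L^2$ with no rate in general, which is why that method gives convergence only in probability. On the other hand, $\la\|g_\la\|^2$ is always summable along $\la=2^{-j}$. We slow the walk down so that $F$ has bounded second moment per unit time. Two energy computations then bound all error terms by this summable quantity.

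Several ingredients are borrowed. Almost sure consequences of such spectral summability were found by Derriennic and Lin \cite{DL} and by Cuny and Peligrad \cite{CP}. The latter work is the closest to ours: it proves a central limit theorem for reversible chains started at a point, under the condition of \cite{KV} reinforced by a squared iterated logarithm. Time changes serve in \cite{BM,BCKW} to obtain heat kernel bounds, and ours is modelled on that of \cite{BCKW}, with $F$ in place of the displacement. We also use the forward--backward martingales of Lyons and Zheng \cite{LZ}. The two energy computations are versions of the Caccioppoli inequality and of Moser's device of testing an equation with a power of its solution. What is new, to our knowledge, is their combination in Lemmas \ref{variance} and \ref{remainder}, and the resulting Theorem \ref{maximal}. The intermediate results of \cite{CFP}, such as uniform sublinearity, are neither used nor recovered.

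\subsection{Outline of the paper}
Section \ref{environment} describes the environment seen from the walk and checks the examples. In Section \ref{corrector} we define the corrector, state the maximal inequality and a lower bound for the diffusion matrix, and deduce Theorem \ref{main} and Corollary \ref{strong}. These two estimates are proved in Sections \ref{sec:maximal} and \ref{sec:positive}. The appendix contains the proofs of some standard facts on point processes.

\section{The random environment}\label{environment}

\subsection{Palm measure}\label{palm}
Let $\tau_x\om$ be the environment translated by $-x$, each point keeping its mark. Note that $\rho>0$ by (V). The Palm distribution $\bbP_0$ is the probability on environments with $0\in\xi$ determined by Campbell's formula \cite{DV}:
\begin{equation}\label{campbell}
\bbE\sum_{x\in\xi\cap B}f(\tau_x\om)=\rho\,|B|\;\bbE_0f ,
\end{equation}
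for measurable $f\geq0$ and bounded Borel sets $B$ of volume $|B|$. Below, a \emph{function} is a measurable $f(\om)$ and a \emph{form} is a measurable $F(\om,x)$, where $0,x\in\xi$. The next lemma is well known (cf.\ \cite{FSS}) and is proved in the appendix.

\begin{lemma}\label{basic}
Let $\xi$ be stationary and ergodic, with $\rho>0$ and $\rho_2<\infty$.
\begin{enumerate}[\rm(i)]
\item $\bbE_0\sum_{x\in\xi}c(0,x)(1+|x|^2)<\infty$.
\item $\bbE_0\sum_{x\in\xi}F(\om,x)=\bbE_0\sum_{x\in\xi}F(\tau_x\om,-x)$ for every form $F\geq0$.
\item If $\bbP_0$--a.s.\ $f(\tau_x\om)=f(\om)$ for all $x\in\xi$, then $f$ is $\bbP_0$--a.s.\ constant.
\end{enumerate}
\end{lemma}

By (ii), a property that holds $\bbP_0$--a.s.\ also holds $\bbP_0$--a.s.\ at all the environments $\tau_x\om$, $x\in\xi$, simultaneously. We therefore discard null sets without comment. In particular $w(x)<\infty$ for all $x\in\xi$ by (i), and the DTRW is well defined.

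\subsection{The environment seen from the walk}
From now on $X_n$ is the DTRW started at $0$, and $\om_n=\tau_{X_n}\om$. For events concerning the walk, ``almost surely'' means $P_{0,\om}$--a.s.\ for $\bbP_0$--a.e.\ $\om$. Define
\[
\pi(d\om)=\frac{w(0)}{\bbE_0w(0)}\,\bbP_0(d\om),\qquad
QF(\om)=\sum_{x\in\xi}p(0,x)F(\om,x),\qquad
\int F\,d\mu=\int QF\,d\pi .
\]
Thus $\pi$ is a probability equivalent to $\bbP_0$, and $\mu$ is the law of $(\om_0,X_1)$ when $\om_0$ has law $\pi$. We write $(\cdot,\cdot)_\mu$ and $\|\cdot\|_\mu$ for the scalar product and norm of $L^2(\mu)$. By Lemma \ref{basic}(ii) and the symmetry of $c$, the measure $\mu$ is invariant under the reversal $(\om,x)\mapsto(\tau_x\om,-x)$.

A form is \emph{antisymmetric} if it changes sign under reversal. We regard a function $f$ as a form not depending on $x$, and put
\[
\tilde f(\om,x)=f(\tau_x\om),\qquad \nabla f=\tilde f-f .
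\]
Then $\nabla f$ is antisymmetric. If $f$ is bounded and $F\in L^2(\mu)$ is antisymmetric, reversal gives $(\tilde f,F)_\mu=-(f,F)_\mu$, that is,
\begin{equation}\label{parts}
\int f\,QF\,d\pi=-\tfrac12(\nabla f,F)_\mu .
\end{equation}

The invariance of $\mu$ shows that the Markov chain $(\om_n)$ is reversible with respect to $\pi$. It is also ergodic. Indeed, if $f$ is bounded and $Q\nabla f=0$, then $\|\nabla f\|_\mu=0$ by \eqref{parts}. Since $c>0$, Lemma \ref{basic}(iii) shows that $f$ is constant.

We shall need two time changes. Let $\sigma_0,\sigma_1,\dots$ be exponential variables of mean one, independent of each other and of everything else, and include them in $P_{0,\om}$. Given a function $m>0$ in $L^1(\pi)$, set
\begin{equation}\label{clock}
T_n=\sum_{k<n}m(\om_k)\,\sigma_k,\qquad N_t=\sup\{n:T_n\leq t\}.
\end{equation}
When $\om_0$ has law $\pi$, the sequence $(\om_k,\sigma_k)$ is stationary and ergodic, being the product of an ergodic sequence and an i.i.d.\ one. Hence, almost surely,
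\begin{equation}\label{lln}
T_n/n\to\int m\,d\pi,\qquad N_t/t\to\Bigl(\int m\,d\pi\Bigr)^{-1}.
\end{equation}

\subsection{The examples satisfy the assumptions}\label{examples}
The homogeneous Poisson process is ergodic and has $\rho_2<\infty$. The probability in (V) equals $\exp(-\rho K^d|\Lambda|)$, so (V) holds for large $K$.

A diluted lattice is obtained from a nonempty locally finite set, invariant under a lattice of full rank, by keeping each site independently with probability $\theta\in(0,1]$. As in \cite[Appendix A]{CFP}, it is made stationary by a translation chosen uniformly in a fundamental cell. The translated periodic set is ergodic, because its realizations are translates of one another. The diluted set is then ergodic by Lemma \ref{marking}, and clearly $\rho_2<\infty$. For every value of the translation, each box contains at least $k(K)$ sites, where $k(K)\to\infty$ as $K\to\infty$. The probability in (V) is therefore at most $(1-\theta)^{k(K)|\Lambda|}$, and (V) holds for large $K$. The conclusion of Corollary \ref{strong} is invariant under translations of $\om$, so it is also valid without the random translation.

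Finally, the general point processes of \cite[Section 2.3]{CFP} are stationary and ergodic, and $\rho_2<\infty$ is assumed in their theorem. Their hypothesis (H1) provides, for each $\theta<1$, a scale $K$ and a random set of ``white'' sites $z\in\bbZ^d$ that stochastically dominates Bernoulli site percolation with parameter $\theta$. By definition, every white site has $\xi(B_z)>0$. The probability in (V) is thus at most $(1-\theta)^{|\Lambda|}$, and we take $\theta=1-2^{-10}$. Their hypothesis (H2) is not needed.

\section{The corrector field}\label{corrector}

\subsection{Potential forms and the corrector}
We use the construction by projection of \cite{MP,CFP}. Let $\cH_\nabla$ be the closure in $L^2(\mu)$ of $\{\nabla f:f\text{ bounded}\}$. Its elements are antisymmetric. The coordinate forms $(\om,x)\mapsto x_i$ are antisymmetric as well, and lie in $L^2(\mu)$ by Lemma \ref{basic}(i). Let $\chi_i$ be the orthogonal projection of $-x_i$ on $\cH_\nabla$, and set
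\[
\Phi_i=x_i+\chi_i,\qquad D_{ij}=(\Phi_i,\Phi_j)_\mu .
\]
Since $\Phi_i$ is antisymmetric and orthogonal to $\cH_\nabla$, \eqref{parts} gives $Q\Phi_i=0$. Moreover,
\begin{equation}\label{variational}
v\cdot Dv=\inf_{f\text{ bounded}}\|v\cdot x+\nabla f\|_\mu^2,\qquad v\in\bbR^d .
\end{equation}
For a form $F$, write
\[
S_n(F)=\sum_{k<n}F(\om_k,X_{k+1}-X_k).
\]
Then $X_n=S_n(\Phi)-S_n(\chi)$ and $S_n(\nabla f)=f(\om_n)-f(\om_0)$.

\subsection{Two estimates and the proof of Theorem \ref{main} and Corollary \ref{strong}}

\begin{theorem}\label{maximal}
Let $F\in L^2(\mu)$ be antisymmetric. For $\bbP_0$--a.e.\ $\om$ and all $\delta>0$,
\[
\limsup_{n\to\infty}P_{0,\om}\Bigl(\max_{k\leq n}|S_k(F)|>\delta\sqrt n\Bigr)\leq 70\,\delta^{-2}\,\|F\|_\mu^2 .
\]
\end{theorem}

\begin{proposition}\label{positive}
The matrix $D$ is positive definite.
\end{proposition}

We also need the martingale invariance principle \cite[Theorem VIII.3.33]{JS}, in the following form. Let $(M_n,\cF_n)$ be a square integrable martingale in $\bbR^d$, with $M_0=0$ and increments $\Delta_k=M_{k+1}-M_k$. Suppose that, in probability and for every $\delta>0$,
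\begin{equation}\label{lindeberg}
\frac1n\sum_{k<n}E\bigl[\Delta_k\Delta_k^{T}\,\big|\,\cF_k\bigr]\to D,\qquad
\frac1n\sum_{k<n}E\bigl[|\Delta_k|^2\mathbf 1_{\{|\Delta_k|>\delta\sqrt n\}}\,\big|\,\cF_k\bigr]\to0 .
\end{equation}
Then $\eps M_{\lfloor t/\eps^2\rfloor}$ converges weakly to a Brownian motion with diffusion matrix $D$.

\begin{proof}[Proof of Theorem \ref{main}]
For a.e.\ $\om$, the process $S_n(\Phi)$ is a square integrable martingale under $P_{0,\om}$, because $Q\Phi=0$, $\Phi_i\in L^2(\mu)$ and $\pi$ is stationary. The ergodic theorem for $(\om_k)$, applied to $Q(\Phi_i\Phi_j)$, gives the first limit in \eqref{lindeberg} almost surely. Applied to $Q(|\Phi|^2\mathbf 1_{\{|\Phi|>a\}})$, it bounds the upper limit of the second average by $\int|\Phi|^2\mathbf 1_{\{|\Phi|>a\}}\,d\mu$ for every integer $a$. This tends to $0$ as $a\to\infty$. So $S_n(\Phi)$ satisfies the invariance principle with matrix $D$.

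Fix $i$ and choose bounded functions $f_j$ with $\|\chi_i-\nabla f_j\|_\mu\to0$. We have $|S_k(\nabla f_j)|\leq2\sup|f_j|$. Hence Theorem \ref{maximal}, applied to $\chi_i-\nabla f_j$, shows that for a.e.\ $\om$ and all $j$ and $\delta$,
\begin{equation}\label{negligible}
\limsup_{n\to\infty}P_{0,\om}\Bigl(\max_{k\leq n}|S_k(\chi_i)|>2\delta\sqrt n\Bigr)\leq70\,\delta^{-2}\,\|\chi_i-\nabla f_j\|_\mu^2 .
\end{equation}
Letting $j\to\infty$, we see that the left side vanishes. Together with Proposition \ref{positive}, this proves the theorem for the DTRW, with $D_{DTRW}=D$.

The CTRW is $X_{N_t}$, where $N_t$ is given by \eqref{clock} with $m=1/w(0)$. By \eqref{lln}, almost surely there is no explosion and $\eps^2N_{t/\eps^2}\to t\,\bbE_0w(0)$ locally uniformly in $t$. Since the limit of the rescaled DTRW is continuous, we may compose the two limits. This gives the convergence of the CTRW and \eqref{relation}.
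\end{proof}

\begin{proof}[Proof of Corollary \ref{strong}]
By \eqref{campbell}, for $\bbP$--a.e.\ $\om$ the conclusion of Theorem \ref{main} holds at $\tau_x\om$ for all $x\in\xi$. The walk started at $x$ in $\om$ is the translate by $x$ of the walk started at $0$ in $\tau_x\om$.
\end{proof}

\section{Quenched maximal inequality}\label{sec:maximal}

In this section we prove Theorem \ref{maximal}. The case $F=0$ is trivial, so by homogeneity we assume that $\|F\|_\mu=1$.

\subsection{The slowed walk}
Define $T_n$ and $N_t$ by \eqref{clock} with
\[
m=1+Q(F^2),\qquad\text{so that}\quad\int m\,d\pi=2 .
\]
For a form $G$ put $AG=QG/m$. Then
\begin{equation}\label{bounded}
A(1+F^2)=1 .
\end{equation}
Call $G$ \emph{admissible} if it is antisymmetric and $|G|\leq C(1+|F|)$ for some constant $C$. In that case $G\in L^2(\mu)$, and the functions $AG$ and $A(G^2)$ are bounded. In what follows $A$ is only applied to forms dominated by a multiple of $1+F^2$, so all sums converge absolutely.

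Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the scalar product and norm of $L^2(m\pi)$. For bounded $f$ and admissible $G$, formula \eqref{parts} reads
\begin{equation}\label{parts2}
\langle f,AG\rangle=-\tfrac12(\nabla f,G)_\mu .
\end{equation}
The purpose of the time change is to have \eqref{bounded} and its consequence
\begin{equation}\label{product}
\int(f^2+\tilde f^2)F^2\,d\mu=2\langle f^2,A(F^2)\rangle\leq2\|f\|^2 ,
\end{equation}
where the equality comes from reversal.

The Markov process $\eta_t=\om_{N_t}$ jumps at total rate $1/m\leq1$, and its generator is $Lf=A\nabla f$. By \eqref{parts2}, $\langle f,-Lh\rangle=\frac12(\nabla f,\nabla h)_\mu$. Since $\|\nabla f\|_\mu\leq2\|f\|$, it follows that $-L$ extends to a bounded, nonnegative, self-adjoint operator on $L^2(m\pi)$. In particular $\eta$ is reversible with respect to the probability $m\pi/2$. The resolvent $R_\la=(\la-L)^{-1}$ is given by
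\[
R_\la f(\om)=\int_0^\infty e^{-\la t}E_{0,\om}f(\eta_t)\,dt ,
\]
so it preserves order, and $\la R_\la1=1$. Finally, for admissible $G$, the compensated sum of jumps
\begin{equation}\label{martingale}
M_t(G)=S_{N_t}(G)-\int_0^tAG(\eta_s)\,ds
\end{equation}
is a martingale under $P_{0,\om}$, with
\begin{equation}\label{bracket}
E_{0,\om}\bigl[M_t(G)^2\bigr]=\int_0^tE_{0,\om}\bigl[A(G^2)(\eta_s)\bigr]\,ds .
\end{equation}

\subsection{Resolvent estimates}
From now on $\la$ ranges over $\{2^{-j}:j\geq0\}$, in both sums and limits.

\begin{lemma}\label{square}
For every admissible $G$, we have $\sum_\la\la\|R_\la AG\|^2\leq2\|G\|_\mu^2$.
\end{lemma}

\begin{proof}
Let $f=R_\la AG$. By \eqref{parts2},
\[
\tfrac12\|\nabla f\|_\mu^2\leq\langle f,(\la-L)f\rangle=\langle f,AG\rangle\leq\tfrac12\|\nabla f\|_\mu\|G\|_\mu .
\]
Hence $\|\nabla f\|_\mu\leq\|G\|_\mu$, and so $\langle R_\la AG,AG\rangle\leq\frac12\|G\|_\mu^2$. Let $\gamma$ be the spectral measure of $AG$ for $-L$. Letting $\la\to0$, we find $\int s^{-1}\gamma(ds)\leq\frac12\|G\|_\mu^2$. It remains to integrate against $\gamma$ the bound
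\[
\sum_\la\frac{\la}{(\la+s)^2}\leq\sum_{\la\leq s}\frac\la{s^2}+\sum_{\la>s}\frac1\la\leq\frac4s .\qedhere
\]
\end{proof}

Now define
\[
g_\la=R_\la AF,\qquad H_\la=F+\nabla g_\la .
\]
The function $g_\la$ is bounded and $H_\la$ is admissible. The equation $(\la-L)g_\la=AF$ and Lemma \ref{square} give
\begin{equation}\label{summable}
AH_\la=\la g_\la,\qquad\sum_\la\la\|g_\la\|^2\leq2 .
\end{equation}
We often drop the index $\la$ from $g_\la$ and $H_\la$. Squaring $F=H-\nabla g$, we obtain
\begin{equation}\label{polar}
2H\nabla g=H^2+(\nabla g)^2-F^2 .
\end{equation}
The next lemma controls the quenched variance of the martingale $M(H_\la)$. The one after it controls the difference between this martingale and $S(F)$.

\begin{lemma}\label{variance}
For $\bbP_0$--a.e.\ $\om$, we have $\limsup_{\la\to0}\la R_\la A(H_\la^2)(\om)\leq1$.
\end{lemma}

\begin{proof}
The form $G_\la=(g+\tilde g)F$ is admissible, and $\|G_\la\|_\mu^2\leq4\|g\|^2$ by \eqref{product}. Since $(g+\tilde g)\nabla g=\nabla(g^2)$,
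\[
H\nabla g=(g+\tilde g)H-2gH=G_\la+\nabla(g^2)-2gH .
\]
Apply $A$, and note that $A(gH)=g\,AH=\la g^2$. This gives
\[
A(H\nabla g)=AG_\la+L(g^2)-2\la g^2\leq AG_\la-(\la-L)(g^2).
\]
Applying $R_\la$, we get $R_\la A(H\nabla g)\leq R_\la AG_\la-g^2\leq R_\la AG_\la$. By \eqref{polar} and \eqref{bounded} we have $A(H^2)\leq1+2A(H\nabla g)$. Therefore
\[
\la R_\la A(H^2)\leq1+2\la R_\la AG_\la .
\]
Keeping a single term of the sum in Lemma \ref{square},
\[
\|\la R_\la AG_\la\|^2\leq2\la\|G_\la\|_\mu^2\leq8\la\|g_\la\|^2 .
\]
By \eqref{summable}, the series $\sum_\la(\la R_\la AG_\la)^2$ is integrable with respect to $m\pi$. Its terms thus tend to $0$ for $\bbP_0$--a.e.\ $\om$.
\end{proof}

\begin{lemma}\label{remainder}
Almost surely, $\sqrt\la\,\sup_{t\leq1/\la}|g_\la(\eta_t)|\to0$ as $\la\to0$.
\end{lemma}

\begin{proof}
We first bound the energy of $g^2$. Write $\nabla(g^3)=q\nabla g$, where $q=g^2+g\tilde g+\tilde g^2$ satisfies
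\[
\tfrac34(g+\tilde g)^2\leq q\leq\tfrac32(g^2+\tilde g^2).
\]
By \eqref{summable}, \eqref{parts2} and \eqref{polar},
\[
4\la\|g^2\|^2=4\langle g^3,AH\rangle=-2\int q\,H\nabla g\,d\mu\leq\int qF^2\,d\mu-\int q\,(\nabla g)^2\,d\mu .
\]
The bounds on $q$ and \eqref{product} now yield
\begin{equation}\label{energy}
4\la\|g^2\|^2+\tfrac34\|\nabla(g^2)\|_\mu^2\leq3\|g\|^2 .
\end{equation}

Let $\mathbf E$ denote expectation when $\eta_0$ has the reversible law $m\pi/2$. We claim that, for bounded $f$ and $T>0$,
\begin{equation}\label{lz}
\mathbf E\sup_{t\leq T}f(\eta_t)^2\leq\|f\|^2+9T\|\nabla f\|_\mu^2 .
\end{equation}
Following \cite{LZ}, consider
\begin{align*}
M_t&=f(\eta_t)-f(\eta_0)-\int_0^tLf(\eta_s)\,ds,\\
\hat M_t&=f(\eta_{T-t})-f(\eta_T)-\int_{T-t}^TLf(\eta_s)\,ds .
\end{align*}
Direct substitution shows that
\[
f(\eta_t)-f(\eta_0)=\tfrac12\bigl(M_t+\hat M_{T-t}-\hat M_T\bigr),\qquad t\leq T .
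\]
By reversibility, $\sup_{t\leq T}|\hat M_t|$ and $\sup_{t\leq T}|M_t|$ have the same law. Since $M=M(\nabla f)$, Doob's inequality and \eqref{bracket} give $\mathbf E\sup_{t\leq T}M_t^2\leq4\,\mathbf EM_T^2=2T\|\nabla f\|_\mu^2$. Hence
\[
\mathbf E\sup_{t\leq T}\bigl(f(\eta_t)-f(\eta_0)\bigr)^2\leq\tfrac92\,T\|\nabla f\|_\mu^2 .
\]
As $\mathbf Ef(\eta_0)^2=\frac12\|f\|^2$, the claim follows.

Take $f=g_\la^2$ and $T=1/\la$ in \eqref{lz}, and use \eqref{energy} and \eqref{summable}:
\[
\mathbf E\sum_\la\la^2\sup_{t\leq1/\la}g_\la(\eta_t)^4\leq37\sum_\la\la\|g_\la\|^2<\infty .
\]
Since $m\pi$ is equivalent to $\bbP_0$, the terms of the series on the left tend to $0$ almost surely.
\end{proof}

\subsection{Proof of Theorem \ref{maximal}}
By \eqref{martingale} and $AH=\la g$,
\[
S_{N_t}(F)=M_t(H)+g(\eta_0)-g(\eta_t)+\la\int_0^tg(\eta_s)\,ds .
\]
Given $n$, let $\la$ be the dyadic number with $3n\leq1/\la<6n$. By \eqref{lln}, $T_n/n\to2$. Thus, almost surely, for all large $n$ we have $T_n\leq1/\la$, and consequently
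\[
\max_{k\leq n}|S_k(F)|\leq\sup_{t\leq1/\la}|M_t(H_\la)|+3\sup_{t\leq1/\la}|g_\la(\eta_t)| .
\]
The last term is almost surely $o(\sqrt n)$ by Lemma \ref{remainder}. By \eqref{bracket}, the second moment of $M_{1/\la}(H_\la)$ under $P_{0,\om}$ is at most $eR_\la A(H_\la^2)(\om)$. Doob's inequality then gives
\[
P_{0,\om}\Bigl(\sup_{t\leq1/\la}|M_t(H_\la)|>\tfrac12\delta\sqrt n\Bigr)
\leq\frac{4e}{\delta^2n}\,R_\la A(H_\la^2)(\om)
\leq\frac{24e}{\delta^2}\,\la R_\la A(H_\la^2)(\om).
\]
Since $24e<70$, Lemma \ref{variance} completes the proof. None of the exceptional sets depends on $\delta$. \qed

\begin{remark}
The point process played no role in this section. The proof applies as written to any stationary, ergodic, reversible Markov chain $(\om_n)$, if forms are read as functions of $(\om_0,\om_1)$ and $Q$ as conditional expectation given $\om_0$. Suppose that $V\in L^2(\pi)$ satisfies the condition of Kipnis and Varadhan, namely $|\int Vf\,d\pi|\leq C\|\nabla f\|_\mu$ for all bounded $f$. By Riesz's theorem and \eqref{parts}, $V=QF$ for some $F\in\cH_\nabla$. Then $\sum_{k<n}V(\om_k)$ is the sum of the martingale $S_n(V-F)$, which is treated like $S_n(\Phi)$, and of $S_n(F)$, which is negligible as in \eqref{negligible}. So the invariance principle of \cite{KV} holds from $\pi$--almost every starting point, as was asked in \cite[Remark 1.7]{KV}.
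\end{remark}

\section{Positivity of the diffusion matrix}\label{sec:positive}

In this section we prove Proposition \ref{positive}, by the classical method of bounding a conductivity from below with disjoint crossings; see \cite[Chapter 11]{K}.

Call $z\in\bbZ^d$ \emph{occupied} if $\xi(B_z)>0$, and \emph{vacant} otherwise. Consider the planar rectangle
\[
\Lambda_n=\{0,\dots,2n\}\times\{1,\dots,n\}\times\{0\}^{d-2},\qquad|\Lambda_n|\leq3n^2 .
\]
A \emph{crossing} is a self-avoiding nearest neighbor path of occupied sites of $\Lambda_n$ from the side $z_1=0$ to the side $z_1=2n$.

\begin{lemma}\label{crossings}
For $n\geq5$, with probability at least $1/2$ there are at least $n/2$ vertex-disjoint crossings.
\end{lemma}

\begin{proof}
Suppose there are fewer. By Menger's theorem, some set $W$ of fewer than $n/2$ sites meets every crossing. Then $W$ and the vacant sites together block every nearest neighbor path in $\Lambda_n$ between the two sides. By planar duality \cite[Chapter 2]{K}, such a blocking set contains a self-avoiding path in $\Lambda_n$ from $z_2=1$ to $z_2=n$, with diagonal steps allowed. Among the first $n$ sites of this path, more than $n/2$ are vacant. There are at most $(2n+1)8^n$ choices for these $n$ sites, and at most $2^n$ choices for the vacant ones among them. By (V), the total probability is at most
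\[
(2n+1)\,8^n\,2^n\,2^{-5n}=(2n+1)\,2^{-n}\leq\tfrac12 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{positive}]
Let $v\neq0$. Since (V) is symmetric in the coordinates, we may relabel them and rescale $v$ so that $v_1=1=\max_i|v_i|$. Fix a bounded function $f$ and put $U(x)=v\cdot x+f(\tau_x\om)$ for $x\in\xi$. Let
\[
\mathcal E_n=\sum_{z\in\Lambda_n}\ \sum_{x\in\xi\cap B_z}\ \sum_{y\in\xi}c(x,y)\bigl(U(y)-U(x)\bigr)^2 .
\]
By \eqref{campbell},
\begin{equation}\label{mean}
\bbE\,\mathcal E_n=\rho K^d|\Lambda_n|\;\bbE_0w(0)\;\|v\cdot x+\nabla f\|_\mu^2 .
\end{equation}

Select one point of $\xi$ in each occupied box, so that each crossing becomes a path in $\xi$. Its steps have length at most $2K\sqrt d$. By \eqref{rates} they satisfy $c(x,y)\geq\kappa$, where $\kappa>0$ depends only on $K,d,c_0,\alpha$. Between the endpoints of such a path, $U$ increases by at least
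\[
2Kn-Kn-Kd-2\sup|f| .
\]
Fix $n\geq5$ so large that this is at least $Kn/2$.

On the event of Lemma \ref{crossings}, the increments of $U$ along the disjoint crossings add up to at least $Kn^2/4$. These crossings have at most $3n^2$ steps in total, all distinct. The Cauchy--Schwarz inequality gives
\[
\mathcal E_n\geq\kappa\,\frac{(Kn^2/4)^2}{3n^2}=\frac{\kappa K^2n^2}{48}.
\]
Hence $\bbE\,\mathcal E_n\geq\kappa K^2n^2/96$, and by \eqref{mean}
\[
\|v\cdot x+\nabla f\|_\mu^2\geq\frac{\kappa K^{2-d}}{288\,\rho\,\bbE_0w(0)} .
\]
The right side does not depend on $f$, so $v\cdot Dv>0$ by \eqref{variational}.
\end{proof}

\appendix

\section{Miscellanea}

\begin{lemma}\label{marking}
A stationary ergodic point process with i.i.d.\ marks is ergodic.
\end{lemma}

\begin{proof}
Let $h$ be bounded and depend only on the marked points in a bounded window. Write $h=h_1+h_2$, where $h_1(\xi)$ is obtained by integrating out the marks. Since $\xi$ is ergodic, the averages of $h_1\circ\tau_x$ over $x$ in large cubes converge in $L^2$ to $\bbE h$. When $|x-y|$ exceeds the diameter of the window, $h_2\circ\tau_x$ and $h_2\circ\tau_y$ are independent and centered given $\xi$, hence orthogonal. So the averages of $h_2\circ\tau_x$ converge in $L^2$ to $0$. Such functions $h$ are dense in $L^2(\bbP)$, and therefore every invariant function in $L^2(\bbP)$ is constant.
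\end{proof}

\begin{proof}[Proof of Lemma \ref{basic}]
Let $C_z=z+[0,1)^d$ for $z\in\bbZ^d$.

(i) By \eqref{campbell}, the Cauchy--Schwarz inequality and stationarity,
\[
\rho\,\bbE_0\,\xi(C_z)=\bbE\sum_{x\in\xi\cap C_0}\xi(x+C_z)\leq\bbE\bigl[\xi(C_0)\,\xi(z+[0,2)^d)\bigr]\leq2^d\rho_2 .
\]
It remains to note that $\sum_z\sup_{x\in C_z}r(x)(1+|x|^2)<\infty$ by \eqref{rates}.

(ii) By \eqref{campbell},
\[
\rho\,\bbE_0\sum_{x\in\xi}F(\om,x)=\sum_{z\in\bbZ^d}\bbE\sum_{x\in\xi\cap C_0}\ \sum_{y\in\xi\cap C_z}F(\tau_x\om,y-x).
\]
By stationarity we may replace the pair $(C_0,C_z)$ with $(C_{-z},C_0)$. Summing over $z$ and using \eqref{campbell} again, we get
\[
\bbE\sum_{y\in\xi\cap C_0}\ \sum_{x\in\xi}F(\tau_x\om,y-x)=\rho\,\bbE_0\sum_{x\in\xi}F(\tau_x\om,-x).
\]

(iii) By \eqref{campbell}, $\bbP$--a.s.\ the value $f(\tau_x\om)$ is the same for all $x\in\xi$. For $a\in\bbR$, the event that $f(\tau_x\om)>a$ for some $x\in\xi$ is translation invariant, so it has probability $0$ or $1$ by Lemma \ref{marking}. By \eqref{campbell} once more, $\bbP_0(f>a)\in\{0,1\}$ for every $a$.
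\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS} S.~Andres, J.-D.~Deuschel, M.~Slowik, \emph{Invariance principle for the random conductance model in a degenerate ergodic environment}, Ann. Probab. \textbf{43} (2015), 1866--1891.

\bibitem{BM} M.~Ba, P.~Mathieu, \emph{A Sobolev inequality and the individual invariance principle for diffusions in a periodic potential}, SIAM J. Math. Anal. \textbf{47} (2015), 2022--2043.

\bibitem{BS} P.~Bella, M.~Sch\"affner, \emph{Quenched invariance principle for random walks among random degenerate conductances}, Ann. Probab. \textbf{48} (2020), 296--316.

\bibitem{BB} N.~Berger, M.~Biskup, \emph{Quenched invariance principle for simple random walk on percolation clusters}, Probab. Theory Related Fields \textbf{137} (2007), 83--120.

\bibitem{BCKW} M.~Biskup, X.~Chen, T.~Kumagai, J.~Wang, \emph{Quenched invariance principle for a class of random conductance models with long-range jumps}, Probab. Theory Related Fields \textbf{180} (2021), 847--889; arXiv:2004.01971.

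\bibitem{BP} M.~Biskup, T.~Prescott, \emph{Functional CLT for random walk among bounded random conductances}, Electron. J. Probab. \textbf{12} (2007), 1323--1348.

\bibitem{CF} P.~Caputo, A.~Faggionato, \emph{Diffusivity in one-dimensional generalized Mott variable-range hopping models}, Ann. Appl. Probab. \textbf{19} (2009), 1459--1494.

\bibitem{CFP} P.~Caputo, A.~Faggionato, T.~Prescott, \emph{Invariance principle for Mott variable range hopping and other walks on point processes}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{49} (2013), 654--697; arXiv:0912.4591.

\bibitem{CP} C.~Cuny, M.~Peligrad, \emph{Central limit theorem started at a point for stationary processes and additive functionals of reversible Markov chains}, J. Theoret. Probab. \textbf{25} (2012), 171--188; arXiv:0910.2631.

\bibitem{DV} D.~J.~Daley, D.~Vere-Jones, \emph{An Introduction to the Theory of Point Processes}, Springer, 1988.

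\bibitem{DFGW} A.~De~Masi, P.~A.~Ferrari, S.~Goldstein, W.~D.~Wick, \emph{An invariance principle for reversible Markov processes. Applications to random motions in random environments}, J. Stat. Phys. \textbf{55} (1989), 787--855.

\bibitem{DL} Y.~Derriennic, M.~Lin, \emph{Fractional Poisson equations and ergodic theorems for fractional coboundaries}, Israel J. Math. \textbf{123} (2001), 93--130.

\bibitem{F} A.~Faggionato, \emph{Stochastic homogenization of random walks on point processes}, arXiv:2009.08258.

\bibitem{FSS} A.~Faggionato, H.~Schulz-Baldes, D.~Spehner, \emph{Mott law as lower bound for a random walk in a random environment}, Comm. Math. Phys. \textbf{263} (2006), 21--64.

\bibitem{JS} J.~Jacod, A.~N.~Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.

\bibitem{K} H.~Kesten, \emph{Percolation Theory for Mathematicians}, Birkh\"auser, 1982.

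\bibitem{KV} C.~Kipnis, S.~R.~S.~Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. \textbf{104} (1986), 1--19.

\bibitem{LZ} T.~J.~Lyons, W.~Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque \textbf{157--158} (1988), 249--271.

\bibitem{M} P.~Mathieu, \emph{Quenched invariance principles for random walks with random conductances}, J. Stat. Phys. \textbf{130} (2008), 1025--1046.

\bibitem{MP} P.~Mathieu, A.~Piatnitski, \emph{Quenched invariance principles for random walks on percolation clusters}, Proc. R. Soc. A \textbf{463} (2007), 2287--2307.

\bibitem{SS} V.~Sidoravicius, A.-S.~Sznitman, \emph{Quenched invariance principles for walks on clusters of percolation or among random conductances}, Probab. Theory Related Fields \textbf{129} (2004), 219--244.

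\end{thebibliography}

\end{document}
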